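\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\R{{\mathbb R}}
\newcommand\F{{\mathbb F}}
\newcommand\E{{\mathbb E}}
\newcommand\xc{\operatorname{xc}}
\newcommand\sxc{\operatorname{sxc}}
\newcommand\tr{\operatorname{tr}}
\newcommand\conv{\operatorname{conv}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\cor{\mathrm{COR}}
\newcommand\aut{\mathrm{Aut}}
\newcommand\alt{\mathrm{Alt}}
\newcommand\sym{\mathrm{Sym}}

\title[Primitive Permutation Polytopes]{Extended Formulations of
Primitive Permutation Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P(G)$ be the convex hull of a group $G$ of $n\times n$ permutation
matrices. For every primitive $G$, we determine the size of the smallest
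linear or semidefinite program describing $P(G)$, up to a constant
factor in the exponent. For the alternating group the size is
$2^{\Theta(n)}$. Thus the problem of Hoffman and Mirsky, to describe the
even doubly stochastic matrices, has no subexponential solution of
either kind. For every primitive group not containing the alternating
group, the size is $|G|^{\Theta(1)}$. In particular, the quadratic
assignment polytope on $m$ letters requires size $m^{\Theta(m)}$.
\end{abstract}

\maketitle

\section{Introduction}
A permutation group $G\le S_n$ may be regarded as a set of $n\times n$
matrices, and its convex hull is the {\em permutation polytope} $P(G)$.
Guralnick and Perkinson \cite{GP} related the dimension and the graph of
$P(G)$ to the action of $G$. In optimization one wants more, namely a
description of $P(G)$ by inequalities. For $S_n$, Birkhoff's theorem
gives a description with only $n^2$ inequalities, although there are
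$n!$ vertices. We ask which other groups admit anything comparable.

We allow auxiliary variables and semidefinite constraints. The {\em
extension complexity} $\xc(P)$ of a polytope $P$ is the least number of
facets of a polytope having $P$ as an affine image. The {\em
semidefinite extension complexity} $\sxc(P)$ is the least $r$ such that
$P$ is an affine image of an affine section of the cone of real
$r\times r$ positive semidefinite matrices. We answer the question for
all primitive groups of degree $n\ge3$: both $\log\xc(P(G))$ and
$\log\sxc(P(G))$ are within an absolute constant factor of
\[
\begin{cases}
\log n&\text{if }G=S_n,\\
n&\text{if }G=A_n,\\
\log|G|&\text{otherwise.}
\end{cases}
\]
The first line follows from Birkhoff's theorem and a dimension count.

The second line is Theorem~\ref{alternating}. The problem of describing
$P(A_n)$ goes back to Hoffman and Mirsky \cite{Mi}. Brualdi and Liu
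\cite{BL} conjectured that polynomially many inequalities do not
suffice, and this was proved by Cunningham and Wang \cite{CW} and by
Hood and Perkinson \cite{HP}. Their results leave open the possibility
of a small description with auxiliary variables. To our knowledge, no
superpolynomial lower bound was known even for $\xc(P(A_n))$.

The closest earlier results concern matchings. Rothvoss \cite{Ro} proved
that the perfect matching polytope of a complete graph has exponential
extension complexity, and a recent preprint of OpenAI \cite{OA} proves
the semidefinite analogue. Jia, Svensson and Yuan \cite{JSY} proved an
exponential bound on $\xc$ for bipartite perfect matchings with an odd
number of red edges. The sign of a permutation is not the parity of the
number of its edges in a fixed set, and we know no reduction from these
results to ours.

The third line is Theorem~\ref{primitive}. It says that, for all
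remaining primitive groups, no formulation improves more than
polynomially on listing the vertices. One consequence is
Corollary~\ref{qap}: the quadratic assignment polytope has complexity
$m^{\Theta(m)}$, whereas its projection to the traveling salesman
polytope yields only $2^{\Omega(m)}$ (see \cite{Ro}, and \cite{AT} for
related bounds). Another is Corollary~\ref{components}, which restricts
the structure of an arbitrary permutation group whose polytope has a
small formulation. Theorem~\ref{primitive} depends on the classification
of finite simple groups, but Theorem~\ref{alternating} does not.

As in the work of Lee, Raghavendra and Steurer \cite{LRS}, we turn a
small semidefinite formulation into an approximate sum of squares of low
degree. We then contradict Grigoriev's degree bound for parity
constraints on an expander \cite{Gr}. Such constraints were used for
linear formulations in \cite{GJW}, and the idea of hiding one block
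among many harmless ones is central to \cite{Ro}. Exponential
semidefinite bounds have been obtained in \cite{OA} and, for constraint
satisfaction problems, by Kothari and Lin \cite{KoL}. We do not use
those two papers, but we claim no priority for an exponential transfer
from degree to size, or for the auxiliary Corollary~\ref{correlation}.
Our form of the transfer works inside a nonabelian group, so it can be
applied twice to overlapping sets of points. This is how we handle the
sign.

\section{Semidefinite Factorizations}\label{factorizations}
Logarithms are to base $2$, and implied constants are absolute unless
indicated. The Frobenius norm of a matrix is written $\|\cdot\|_F$.

We have $\sxc(P)\le\xc(P)$, and $\xc(P)$ is at most the number of
vertices. Neither quantity increases on passing to a face or an affine
image. Suppose that $\dim P\ge1$ and $r=\sxc(P)$. The affine section in
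the definition is then proper, so $\dim P<r^2$. The factorization
theorem (\cite{GPT}, \cite{FMPTW}, extending \cite{Ya}) says the
following. Take finitely many affine functions that are nonnegative on
$P$, and form the matrix of their values at the vertices. Then its
entries can be written as $\tr(A_aB_b)$, with positive semidefinite
$r\times r$ matrices $A_a$ indexed by the rows and $B_b$ indexed by the
columns.

We use a standard rescaling (cf.\ \cite{BDP}). It applies with either
the vertices or the functions as columns.

\begin{lemma}\label{rescale}
In such a factorization of a nonzero matrix with entries at most $t$, we
may assume that $\tr A_a\le t$ and $\tr B_b\le r$ for all $a$ and $b$.
\end{lemma}

\begin{proof}
Restrict to the span of the ranges of the $B_b$. Let $B$ have maximal
determinant among their convex combinations. Replace $B_b$ by
$B^{-1/2}B_bB^{-1/2}$ and $A_a$ by $B^{1/2}A_aB^{1/2}$. Now $I$ is a
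convex combination of the $B_b$, so $\tr A_a\le t$. The derivative of
$\det((1-s)I+sB_b)$ at $s=0$ is nonpositive, so $\tr B_b\le r$.
\end{proof}

In the next subsection we show how to introduce parity variables into a
factorization, at the cost of doubling a certain norm each time. We then
show that this norm must be large.

Fix $0<\eta\le1$ such that, for all large even $m$, there is a cubic
graph on $m$ vertices in which at least $\eta|U|$ edges leave each set
$U$ of at most $m/2$ vertices \cite{Bo}. Put $\lambda=16^{60/\eta}$.

\subsection{Gram Matrices}
Let $Z=Z_1\times\dots\times Z_k$ be a product of elementary abelian
$2$-groups. The {\em degree} of a character $\chi$ of $Z$ is the number
of factors $Z_i$ on which it is nontrivial. Its {\em weight} $w(\chi)$
is the product of $(\lambda|Z_i|)^{-1}$ over those factors.

A {\em Gram matrix} of a matrix-valued function $F$ on $Z$ is a positive
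semidefinite block matrix $\rho=(\rho_{\chi\psi})$, with blocks indexed
by pairs of characters, such that
\[
F(z)=\sum_{\chi,\psi}w(\chi)w(\psi)\chi(z)\psi(z)\rho_{\chi\psi}
\qquad(z\in Z).
\]
Now let $\Gamma$ be a finite group. We say that a function $F$ on
$\Gamma\times Z$ has {\em cost at most $t$} if the functions
$F(g,\cdot)$ have Gram matrices $\rho(g)$ with
\[
\|\rho\|:=\big(\E_{g\in\Gamma}\|\rho(g)\|_F^2\big)^{1/2}\le t.
\]
If $Z$ is the empty product, a positive semidefinite $F(g)$ is its own
Gram matrix.

The following is a version of the Powers--St{\o}rmer inequality
\cite{PS}.

\begin{lemma}\label{root}
If $X$ and $Y$ are positive semidefinite, then
\[
\|(X-Y)^2\|_F\le\|X^2-Y^2\|_F.
\]
\end{lemma}

\begin{proof}
If $v$ is a unit eigenvector of $X-Y$ with eigenvalue $\mu$, then
\[
|v^T(X^2-Y^2)v|=|\mu|\,v^T(X+Y)v\ge\mu^2.
\]
Square this and sum over an orthonormal basis of eigenvectors.
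\end{proof}

\begin{lemma}\label{step}
Let $K$ be a finite group, $\Omega$ a generating set containing $1$, and
$Z'$ an elementary abelian $2$-subgroup of $K$. The following holds for
all $q$ that are sufficiently large in terms of $K$, $\Omega$ and $Z'$.

Suppose that $K^q\le\Gamma$ and that $F$ is a function on
$\Gamma\times Z$ of cost at most $t$. For $1\le j\le q$ and $y\in Z'$,
let $h_j(y)\in K^q$ have $j$th coordinate $y$, its other coordinates
being independent and uniform in $\Omega$. Then, for some $j$, the
function
\[
F'(g,z,y)=\E\,F(g\,h_j(y),z)
\]
on $\Gamma\times(Z\times Z')$ has cost at most $2t$.
\end{lemma}

\begin{proof}
Choose Gram matrices for $F$ with $\|\rho\|\le t$. Then
\[
\sigma_{j,y}(g):=\E\,\rho(g\,h_j(y))
\]
is a Gram matrix of $F'(g,\cdot,y)$, and $\|\sigma_{j,y}\|\le t$. We
first choose $j$ so that $\sigma_{j,y}$ depends little on $y$.

Right translation gives an orthogonal representation of $K^q$ on the
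matrix-valued functions on $\Gamma$. Let $T_i$ and $\Pi_i$ be the
averages over $\Omega$ and over $K$ in the $i$th factor. Thus $\Pi_i$ is
an orthogonal projection commuting with $K^q$.

If $\|T_iv\|=\|v\|$, then all the translates of $v$ by $\Omega$
coincide, so $v$ is fixed by $K$. Since $K$ has finitely many
irreducible real representations, there is $\gamma\in(0,1)$, depending
only on $K$ and $\Omega$, with $\|T_i(1-\Pi_i)\|\le\gamma$.

Write $\rho$ as the orthogonal sum of the functions
\[
\rho_J=\prod_{i\in J}(1-\Pi_i)\prod_{i\notin J}\Pi_i\,\rho,
\qquad J\subseteq\{1,\dots,q\}.
\]
We obtain $\sigma_{j,y}$ from $\rho$ by applying $T_i$ for all $i\ne j$
and translating by $y$ in the $j$th factor. Hence, for each $y$,
\[
\sum_j\|\sigma_{j,y}-\sigma_{j,1}\|^2
\le\sum_{J\ne\emptyset}4|J|\gamma^{2|J|-2}\|\rho_J\|^2
\le\frac{4t^2}{1-\gamma^2}.
\]
Put $\Lambda=\lambda|Z'|$ and take $q\ge4\Lambda^4/(1-\gamma^2)$. We can
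then fix $j$ with
\begin{equation}\label{close}
\E_y\|\sigma_{j,y}-\sigma_{j,1}\|\le t/\Lambda^2.
\end{equation}

Fix $g$, and let $X_y$ be the positive semidefinite square root of
$\sigma_{j,y}(g)$. Expand $X_y=\sum_\alpha\alpha(y)\widehat X_\alpha$
over the characters of $Z'$. Stack the symmetric matrices
$w(\alpha)^{-1}\widehat X_\alpha$ in a column $W$, and put
$\rho'(g)=WW^T$. Since $X_y^2=\sigma_{j,y}(g)$, this is a Gram matrix of
$F'(g,\cdot,\cdot)$. Parseval's identity, applied to $X_y$ and to
$X_y-X_1$, gives
\[
W^TW=\widehat X_1^2+\Lambda^2\sum_{\alpha\ne1}\widehat X_\alpha^2
\preceq\E_yX_y^2+\Lambda^2\,\E_y(X_y-X_1)^2.
\]
The Frobenius norm is monotone on positive semidefinite matrices, and
$\|WW^T\|_F=\|W^TW\|_F$. So Lemma~\ref{root} gives
\[
\|\rho'(g)\|_F\le\E_y\|\sigma_{j,y}(g)\|_F
+\Lambda^2\,\E_y\|\sigma_{j,y}(g)-\sigma_{j,1}(g)\|_F.
\]
By Minkowski's inequality and \eqref{close}, $\|\rho'\|\le2t$.
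\end{proof}

\subsection{Parity on an Expander}
Fix a cubic graph on $m$ vertices with the expansion property above. Let
$\Phi$ be its set of $3m$ {\em flags}, that is, incident vertex--edge
pairs. A {\em cell} is the set of three flags at a vertex or the set of
two flags on an edge. There are $M=5m/2$ cells.

For each cell $C$, let $E_C$ be the group of vectors of even weight in
$\F_2^\Phi$ that are supported on $C$. Let $E=\prod_CE_C$ be the
external direct product. For $z\in E$, put $\bar z=\sum_Cz_C$. For
$u\in\F_2^\Phi$ of odd weight, define
\[
f_u(z)=|\bar z+u|-1,
\]
where the bars denote Hamming weight. Since $\bar z$ has even weight,
$f_u\ge0$.

\begin{lemma}\label{parity}
Let $Z=\prod_CZ_C$, where $Z_C$ is an elementary abelian $2$-group
containing $E_C$. Let $F$ be a function on $Z$ with Gram matrix $\rho$.
Suppose that $A\succeq0$ and $\tr(AF(z))=f_u(z)$ for all $z\in E$. Then
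\[
\tr(A)\,\|\rho\|_F\ge4^M/2.
\]
\end{lemma}

\begin{proof}
For $S\subseteq\Phi$, let $\chi_S(z)=(-1)^{\sum_{s\in S}\bar z_s}$, a
character of $E$. Its degree is the number of cells {\em split} by $S$,
meaning that they meet both $S$ and its complement. The graph is
connected, so $\chi_S$ determines $S$ up to complementation.

Suppose that $S$ splits $b$ cells. Let $U$ be the set of vertices all of
whose flags lie in $S$. After complementing $S$ if necessary,
$|U|\le m/2$. An edge leaving $U$ is split or ends at a split vertex, so
$\eta|U|\le3b$. Thus $|S|\le3|U|+2b\le11b/\eta$. Put
$D=\eta m/24=\eta M/60$. We have shown that if $\deg\chi_S\le2D$, then
$S$ or its complement has fewer than $m$ elements.

Following \cite{Gr}, define a linear functional $L$ on the real
functions on $E$ by
\[
L(\chi_S)=(-1)^{\sum_{s\in S}u_s}\qquad\text{for }|S|<m,
\]
and $L(\chi)=0$ for all other characters. Since
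\[
f_u=\sum_{s\in\Phi}\frac{1-(-1)^{u_s}\chi_{\{s\}}}{2}-1,
\]
we have $L(f_u)=-1$.

We claim that the matrix $(L(\chi\psi))$, indexed by the characters of
degree at most $D$, is positive semidefinite. It is block diagonal with
respect to the cosets of the subgroup $\{\chi_S\}$. Fix $\chi_0$ in one
block. For $\chi,\psi$ in that block, write $\chi\chi_0=\chi_S$,
$\psi\chi_0=\chi_{S'}$ and $\chi\psi=\chi_{S''}$, with all three sets of
size less than $m$. Their symmetric difference is empty or is $\Phi$,
and it is too small to be $\Phi$. So
$L(\chi\psi)=L(\chi\chi_0)L(\psi\chi_0)$, which proves the claim.

The matrix $Q_{\chi\psi}=\tr(A\rho_{\chi\psi})$, indexed by the
characters of $Z$, is positive semidefinite. Its entries have absolute
value at most $\tr(A)\|\rho\|_F$. Restricting characters to $E$, which
does not raise degrees, we obtain
\[
-1=\sum_{\chi,\psi}w(\chi)w(\psi)Q_{\chi\psi}L(\chi\psi).
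\]
By the claim, the terms with both degrees at most $D$ have nonnegative
sum.

The characters that are nontrivial on exactly a given set of $i$ factors
have total weight at most $\lambda^{-i}$. So all the weights sum to at
most $2^M$, and those of degree greater than $D$ sum to at most
$2^M\lambda^{-D}=8^{-M}$. It follows that
\[
1\le2\cdot2^M\cdot8^{-M}\tr(A)\|\rho\|_F.\qedhere
\]
\end{proof}

A first application, needed in \S\ref{primitive-groups}, concerns the
correlation polytope $\cor_N=\conv\{xx^T: x\in\{0,1\}^N\}$. Its affine
functions correspond to the polynomials of degree at most two in $x$.
For $\xc$, the following bound is due to Fiorini et al.\ \cite{FMPTW}.

\begin{corollary}\label{correlation}
$\sxc(\cor_N)\ge2^{\Omega(N)}$.
\end{corollary}

\begin{proof}
Take a constant $q$ for which Lemma~\ref{step} holds with
$K=\Omega=Z'=E_C$, for both kinds of cell. Let $\Gamma=\prod_CE_C^q$. An
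element of $E_C$ is a list of two or three bits whose integer sum is
twice a further bit. Squaring these linear equations shows that $\Gamma$
is the vertex set of a face of $\cor_N$, where $N=17qm/2$.

For a choice $j=(j_C)$ of one coordinate from each $E_C^q$, let
$g_j\in E$ be the corresponding projection of $g\in\Gamma$. Fix $u$ of
odd weight. The function $f_u(g_j)$ is nonnegative and is quadratic in
the bits of $g$. So $f_u(g_j)=\tr(A_jB_g)$, where $\tr A_j\le3m$ and
$\tr B_g\le r:=\sxc(\cor_N)$.

Start with $F(g)=B_g$ and apply Lemma~\ref{step} once for each cell.
This selects $j$ and gives a function $F$ on $\Gamma\times E$, of cost
at most $2^Mr$, with
\[
\tr(A_jF(g,z))=f_{u+\bar g_j}(z).
\]
Apply Lemma~\ref{parity} to a $g$ with $\|\rho(g)\|_F\le2^Mr$. We get
$r\ge2^M/(6m)$. Other values of $N$ follow by passing to faces.
\end{proof}

\section{Alternating Groups}
We now prove:

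\begin{theorem}\label{alternating}
There is a constant $c>0$ such that, for all $n\ge3$,
\[
2^{cn}\le\sxc(P(A_n))\le\xc(P(A_n))\le n2^n.
\]
\end{theorem}

The upper bound is dynamic programming. Build a permutation one value at
a time, recording the set of values used and the parity of the number of
inversions so far. The even permutations are the paths between two nodes
of an acyclic network with $n2^n$ arcs, and its unit flow polytope
projects onto $P(A_n)$.

For the lower bound we work with the convex hull of the odd
permutations, which is affinely equivalent to $P(A_n)$. We first
describe the inequalities to be used, and then apply
\S\ref{factorizations}.

\subsection{Hexagon Inequalities}
Suppose that the $n$ points are partitioned into triples, called {\em
sites}. On each site $s$, fix a $3$-cycle $\zeta_s$ and a transposition
$\tau_s$. Let
\[
Y=I+\prod_s\zeta_s.
\]
This $0$--$1$ matrix represents a bipartite graph made of disjoint
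hexagons. The permutation matrices that it dominates entrywise are
products of some of the $\zeta_s$, and so they are even.

The group
\[
\Gamma=\{(\pi,\pi')\in S_n\times S_n:\sgn\pi=\sgn\pi'\}
\]
acts on matrices by $X\mapsto\pi X\pi'^{-1}$. It preserves the standard
inner product and the signs of permutations. Hence
\begin{equation}\label{hexagon}
n-1-\langle a,gY\rangle\ge0
\end{equation}
for every odd permutation $a$ and every $g\in\Gamma$.

A {\em block} is a union of sites. For a block $B$, let $\Omega_B$ be
the set of $h\in\Gamma$ supported on $B$ such that all diagonal entries
of $hY$ equal $1$. Let $K_B=\langle\Omega_B\rangle$. Let $Z_B$ be the
elementary abelian $2$-group of pairs $(\prod_{s\in S}\tau_s,1)$, where
$S$ consists of an even number of sites of $B$.

\begin{lemma}\label{generate}
We have $1\in\Omega_B$ and $Z_B\le K_B$.
\end{lemma}

\begin{proof}
The set $\Omega_B$ contains $(\pi,\pi)$ for every $\pi\in\sym(B)$. It
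also contains $(\zeta_s^{-1},1)$ for every site $s$ of $B$. By
conjugation, $K_B$ contains $(\zeta,1)$ for every $3$-cycle $\zeta$ on
$B$. So it contains $\alt(B)\times1$.
\end{proof}

Thus Lemma~\ref{step} applies to any $q$ disjoint blocks of equal size,
provided $q$ is large in terms of that size. It selects one block $B$
and introduces a variable in $Z_B$. On every other block $B'$ it
averages over $\Omega_{B'}$.

\subsection{The Lower Bound}
Let $q_2$ be large enough for blocks of two sites. Then let $q_1$ be
large enough for blocks of $3q_2$ sites. Both are absolute constants.
Since $P(A_{n-1})$ is a face of $P(A_n)$, and $\sxc(P(A_n))\ge2$ for
$n\ge3$, it suffices to treat $n=9q_1q_2m$ with $m$ large and even. Take
a cubic graph on $m$ vertices as in \S\ref{factorizations}. Partition
the sites into blocks of $3q_2$ sites, and assign $q_1$ of these blocks
to each vertex.

Let $r=\sxc(P(A_n))$. Write the left side of \eqref{hexagon} as
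$\tr(A_aB_g)$, with $\tr A_a\le n$ and $\tr B_g\le r$. The function
$g\mapsto B_g$ has cost at most $r$. We apply Lemma~\ref{step} to it in
two rounds.

In the first round, apply the lemma for each vertex $v$ to the $q_1$
blocks assigned to $v$. Label the $3q_2$ sites of the selected block by
the triples $(v,e,i)$, where $e$ is an edge at $v$ and $1\le i\le q_2$.

In the second round, apply the lemma for each edge $e=vv'$ to the $q_2$
blocks
\[
(v,e,i)\cup(v',e,i),\qquad1\le i\le q_2.
\]
Let $j_e$ be the selected index, and identify the flag $(v,e)$ with the
site $(v,e,j_e)$.

Each cell $C$ now has a selected block. Write $Z_C$ for the group $Z_B$
of that block. By our identification, $E_C\le Z_C$. The $M$ applications
of the lemma produce a function on $\Gamma\times\prod_CZ_C$ of cost at
most $2^Mr$, namely
\[
F(g,z)=\E\,B_{g\,h''(z)\,h'(z)}.
\]
Here $h'(z)$ and $h''(z)$ are the products of the random elements from
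the first and second rounds.

Restrict to $z\in E$. The variables of the first round then act
trivially on the blocks rejected in the second. So the random element
$h=h''(z)h'(z)$ acts on each flag site $s$ as $(\tau_s^{\bar z_s},1)$,
and on each rejected block $B$ of either round as an element of
$\Omega_B$. The flag sites and the rejected blocks partition the $n$
points.

Fix $u\in\F_2^\Phi$ of odd weight, and let
$a=\prod_{s\in\Phi}\tau_s^{u_s}$, an odd permutation. We compute
$\langle a,hY\rangle$. A rejected block $B$ contributes $|B|$, by the
definition of $\Omega_B$. A flag site $s$ contributes $3$ if
$\bar z_s=u_s$. Otherwise it contributes $2$, because $\tau_s$ and
$\tau_s\zeta_s$ each fix one point of $s$. Therefore
\[
n-1-\langle a,hY\rangle=f_u(z).
\]

For every $g\in\Gamma$, the permutation $ga$ is odd and
$\langle ga,ghY\rangle=\langle a,hY\rangle$. It follows that
\[
\tr(A_{ga}F(g,z))=f_u(z)\qquad(z\in E).
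\]
Choose $g$ such that $F(g,\cdot)$ has a Gram matrix of Frobenius norm at
most $2^Mr$. Lemma~\ref{parity} gives $n2^Mr\ge4^M/2$, that is,
$r\ge2^{M-1}/n$. Since $M$ is a fixed positive multiple of $n$, this
proves Theorem~\ref{alternating}.\qed

\section{Primitive Groups}\label{primitive-groups}
The remaining primitive groups are covered by one statement.

\begin{theorem}\label{primitive}
There is a constant $c>0$ such that, for every primitive group
$G\le S_n$ not containing $A_n$,
\[
|G|^c\le\sxc(P(G))\le\xc(P(G))\le|G|.
\]
\end{theorem}

Let $X$ be the set on which $G$ acts. Two observations will be used
throughout. First, for fixed $x\in X$, every real function of $gx$ is a
linear function of the matrix $g$. In particular, $P(G)$ projects onto
the polytope of any equivariant image of an invariant subset of $X$.
Second, conditions of the form $gx\in S_x$, with $S_x\subseteq X$, cut
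out a face of $P(G)$.

Call a subgroup $H$ {\em facial} if $P(H)$ is a face of $P(G)$. By the
second observation, the stabilizer of a subset of $X$ in a facial
subgroup is again facial.

Before the proof we record two consequences.

\begin{corollary}\label{qap}
The quadratic assignment polytope
$\conv\{g\otimes g:g\in S_m\}$ has linear and semidefinite extension
complexity $m^{\Theta(m)}$.
\end{corollary}

\begin{proof}
It has $m!$ vertices and projects onto the polytope of $S_m$ acting on
$2$-subsets. Theorem~\ref{primitive} applies to this action for $m\ge5$.
\end{proof}

Let $B$ be an orbit of a permutation group, or a block of imprimitivity
in an orbit. A {\em primitive component} is a primitive group induced by
the stabilizer of $B$ on an invariant partition of $B$. Its polytope is
a projection of a face, so our two theorems give:

\begin{corollary}\label{components}
Let $G$ be any nontrivial permutation group, and let $r=\sxc(P(G))$.
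Then each primitive component of $G$ is a full symmetric group, an
alternating group of degree $O(\log r)$, or a group of order at most
$r^{O(1)}$.
\end{corollary}

To prove the theorem, we first show that a facial subgroup acting on a
product of two sets gives rise to a correlation polytope. We then use
the O'Nan--Scott theorem \cite{LPS}: a primitive group is affine, almost
simple, of simple diagonal type, or contained in
$\sym(\Delta)\wr S_\ell$ acting on $\Delta^\ell$ with $\ell\ge2$. The
last case includes the twisted wreath products.

From now on $G$ is transitive, $n\ge2$, and $r=\sxc(P(G))$. Since $P(G)$
projects onto a simplex with $n$ vertices, $n\le r^2$. Our goal is
$|G|\le r^{O(1)}$, so factors $n^{O(1)}$ are harmless.

\subsection{Reduction to Correlation Polytopes}
A subset of $\{\pm1\}^N$ {\em shatters} a set of coordinates if it
realizes every sign pattern on them. By the Sauer--Shelah lemma
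\cite{Sa}, a subset with more than $\sum_{i<k}\binom Ni$ elements
shatters some $k$ coordinates.

\begin{lemma}\label{patterns}
Let $\phi,\psi$ map the vertices of a face of $P(G)$ to $\{\pm1\}^N$,
and suppose that each product $\phi_i\psi_j$ is affine on that face. Let
$\alpha>0$. If at least $2^{\alpha N}$ values of $\phi$ each occur
together with at least $2^{\alpha N}$ values of $\psi$, then
$N=O_\alpha(\log r)$.
\end{lemma}

\begin{proof}
Choose $\beta>0$, depending only on $\alpha$, so that
$k=\lfloor\beta N\rfloor$ satisfies
$\sum_{i\le k}\binom Ni\le2^{\alpha N/2}$. For each of the given values
of $\phi$, the accompanying values of $\psi$ shatter a $k$-set $J$. At
least $2^{\alpha N/2}$ values of $\phi$ share the same $J$, and these
shatter a $k$-set $I$.

So $(\phi_i\psi_j)_{i\in I,j\in J}$ maps the face onto
$\conv\{xy^T:x,y\in\{\pm1\}^k\}$. The matrices of trace $k$ form its
face $\conv\{xx^T\}$, which is affinely equivalent to $\cor_{k-1}$. Now
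apply Corollary~\ref{correlation}.
\end{proof}

We write $H^Y$ for the permutation group induced by $H$ on $Y$.

\begin{lemma}\label{product}
Let $H$ be a facial subgroup acting on sets $Y_1$ and $Y_2$. Suppose
that some $H$-invariant subset of $X$ maps equivariantly onto
$Y_1\times Y_2$. Then
\[
\mu:=\min\{|H^{Y_1}|,|H^{Y_2}|\}\le r^{O(1)}.
\]
\end{lemma}

\begin{proof}
We may assume that $\mu$ is large and at least $n^6$. Choose points
$y_1,y_2,\dots$ of $Y_1$, where $y_i$ has an orbit of length $d_i\ge2$
under the stabilizer of its predecessors. Stop when the product of the
$d_i$ first reaches $\mu^{1/3}$. As $d_i\le n$, the product is at most
$\mu^{1/2}$.

The stabilizer $H_1$ of these points induces a group of order at least
$\mu^{1/2}$ on $Y_2$. So we can continue the sequence with points of
$Y_2$, until the product of the new $d_i$ also lies between $\mu^{1/3}$
and $\mu^{1/2}$.

For each $i$, choose independently a uniformly random function
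$\theta_i$ from the set containing $y_i$ to
$\{\pm1\}^{\lceil\log d_i\rceil}$. Let $\phi(g)$ list the values
$\theta_i(gy_i)$ for the points in $Y_1$, and let $\psi(g)$ do the same
for $Y_2$. Each list has at most $\log\mu$ signs. Pad both with
constants to length $N=\lceil\log\mu\rceil$. Each product of a
coordinate of $\phi$ and a coordinate of $\psi$ is a function of $gx$
for a single $x\in X$, and so it is linear on $P(H)$.

Let $g,g'$ be independent and uniform in $H$. Given their values at the
earlier points, $gy_i=g'y_i$ has probability at most $1/d_i$. Averaging
over the $\theta_i$, we find that $\phi(g)=\phi(g')$ has probability at
most
\[
\prod_i\Big(\frac2{d_i}-\frac1{d_i^2}\Big)\le\prod_id_i^{-1/3}
\le\mu^{-1/9},
\]
the products being over the points in $Y_1$. The same bound holds for
$\psi(g)=\psi(g')$ when $g,g'$ are independent in a random coset of
$H_1$. The two bounds involve different $\theta_i$, so we can fix
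functions for which both hold.

By Markov's inequality, $\psi$ takes at least $\mu^{1/9}/2$ values on
each of at least half the cosets of $H_1$. The function $\phi$ is
constant on cosets. By Cauchy--Schwarz it takes at least $\mu^{1/9}/4$
values on the union of these cosets. Lemma~\ref{patterns} applies with
$\alpha=1/10$.
\end{proof}

\subsection{Affine Groups}
A {\em base} is a sequence of points with trivial pointwise stabilizer.
We use the following form of Pyber's conjecture, proved by Halasi,
Liebeck and Mar\'oti \cite{HLM}: a primitive group $G$ of degree $n$ has
a base of size at most $2\log|G|/\log n+24$.

\begin{lemma}\label{affine}
If $G$ is primitive of affine type, then $|G|\le r^{O(1)}$.
\end{lemma}

\begin{proof}
Here $X=\F_p^d$, and the stabilizer $H$ of $0$ is linear and facial. We
may assume that $|H|\ge n^{100}$, which forces $d\ge100$.

Take a base for $H$ of size at most $3\log|H|/\log n$. The indices in
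its stabilizer chain are at most $n$ and have product $|H|$. Those less
than $n^{1/6}$ have product at most $|H|^{1/2}$. So we can retain points
$x_1,\dots,x_{2t}$, with $t\ge\log|H|/(5\log n)$, each having an orbit
of length at least $n^{1/6}$ under the stabilizer of the retained points
before it.

Let $W=\F_p^{\lfloor d/12\rfloor}$. Then $|W|^2\le n^{1/6}$ and
$|W|\ge\max\{256,n^{1/24}\}$. Choose a uniformly random linear map
$\pi=(\pi_1,\pi_2)\colon X\to W\oplus W$. Suppose that $v$ is uniform in
a fixed set of at least $|W|^2$ vectors. The collision probability of
$\pi(v)$ has mean at most $2/|W|^2$ over the choice of $\pi$. By
Jensen's inequality, its Shannon entropy has mean at least
$2\log|W|-1$.

Apply this to $v=gx_i$, with $g$ uniform in $H$, conditionally on
$gx_1,\dots,gx_{i-1}$. The chain rule shows that, for some $\pi$, the
sequence $(\pi(gx_i))_{i\le2t}$ has entropy at least $2t(2\log|W|-1)$.
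It therefore takes at least $4^{-t}|W|^{4t}$ values.

Prescribing $\pi_2(gx_i)$ for $i\le t$ and $\pi_1(gx_j)$ for $j>t$ cuts
out a face of $P(H)$. On one of these faces, the pairs $(\phi,\psi)$
given by
\[
\phi(g)=(\pi_1(gx_i))_{i\le t},\qquad\psi(g)=(\pi_2(gx_j))_{j>t}
\]
fill a proportion at least $4^{-t}$ of $W^t\times W^t$. Note that
$\frac124^{-t}|W|^t\ge|W|^{t/2}$. Hence at least $|W|^{t/2}$ values of
$\phi$ each occur with at least $|W|^{t/2}$ values of $\psi$.

On this face, for $i\le t<j$, the single point $g(x_i+x_j)=gx_i+gx_j$
determines both $\pi_1(gx_i)$ and $\pi_2(gx_j)$. Encode the elements of
$W$ injectively by $\lceil\log|W|\rceil$ signs. Lemma~\ref{patterns},
with $\alpha=1/4$, gives $t\log|W|=O(\log r)$. Since
$t\log|W|\ge\log|H|/120$, we are done.
\end{proof}

\subsection{Product and Diagonal Actions}
For a subgroup of $\sym(\Delta)\wr S_\ell$, the {\em $i$th coordinate
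group} is the group induced on the $i$th copy of $\Delta$ by the
stabilizer of the index $i$.

\begin{lemma}\label{cartesian}
Suppose that $X=\Delta^\ell$, and let $H\le\sym(\Delta)\wr S_\ell$ be a
facial subgroup of $G$ fixing a point $o$. If its coordinate groups have
order at most $\kappa$, then $|H|\le\kappa\,r^{O(1)}$.
\end{lemma}

\begin{proof}
Let $H_i$ be the stabilizer in $H$ of the index set $\{1,\dots,i\}$. It
has index at most $2^\ell\le n$. It is facial, being the stabilizer of
the set of points that differ from $o$ in exactly the first $i$
coordinates.

Let $N_i$ be the kernel of $H_i$ on $\Delta^i$. Then
$H=N_0\ge\dots\ge N_\ell=1$ and $|N_i:N_{i+1}|\le\ell\kappa$. Also $N_i$
is faithful on $\Delta^{\ell-i}$. Apply Lemma~\ref{product} to $H_i$
acting on $\Delta^i\times\Delta^{\ell-i}$. There is an absolute constant
$C$ such that, for each $i$, either $|H:N_i|\le nr^C$ or $|N_i|\le r^C$.

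Take the largest $i$ satisfying the first inequality. If $i=\ell$, we
are done. Otherwise $|N_{i+1}|\le r^C$, and
$|H|\le n\ell\kappa r^{2C}$.
\end{proof}

\begin{lemma}\label{wreath}
If $G$ is primitive and is of simple diagonal type or preserves a
product structure $X=\Delta^\ell$ with $\ell\ge2$, then
$|G|\le r^{O(1)}$.
\end{lemma}

\begin{proof}
Consider first the product case. By primitivity, $G$ is transitive on
the $\ell$ indices, so its coordinate groups have a common order
$\kappa$. Let $H$ be a point stabilizer, and let $H_1$ be as in the
previous proof. Since $|G:H_1|\le n\ell$, the group $H_1$ induces groups
of order at least $\kappa/(n\ell)$ on both $\Delta$ and
$\Delta^{\ell-1}$. Lemma~\ref{product} gives $\kappa\le r^{O(1)}$, and
Lemma~\ref{cartesian} finishes this case.

In the diagonal case, $X$ is the set of cosets $[t_1,\dots,t_k]$ of the
diagonal subgroup in $T^k$, with $T$ nonabelian simple. The stabilizer
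of $o=[1,\dots,1]$ lies in $\aut(T)\times S_k$. Since $T$ is generated
by two elements, $|\aut(T)|\le|T|^2\le n^2$. So we may assume that
$k\ge3$.

The subgroup $H$ of $G_o$ fixing the index $k$ is then the stabilizer in
$G_o$ of $\{[1,\dots,1,t]:t\in T\}$, and so it is facial. Normalizing
the last entry to $1$ identifies $X$ with $T^{k-1}$, and
$H\le\aut(T)\wr S_{k-1}$. Apply Lemma~\ref{cartesian}, and note that
$|G:H|\le nk$.
\end{proof}

\subsection{Almost Simple Groups}
By a theorem of Liebeck \cite{Li} (see also \cite{LS}), an almost simple
primitive group satisfies $|G|\le n^{O(1)}$ unless its socle $T$ and its
action are as follows.
\begin{enumerate}
\item $T=A_m$, acting on $k$-subsets or on partitions into parts of
equal size.
\item $T$ is classical, acting on an orbit of subspaces of its natural
module $V$. When there is a form, the subspaces are totally singular,
nondegenerate, or nonsingular of dimension one.
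\item $T=\mathrm{PSL}(V)$, acting on pairs $\{U,U'\}$ of subspaces of
complementary dimensions, with $U<U'$ or $V=U\oplus U'$.
\item $T=\mathrm{Sp}(V)$ in characteristic $2$, acting on the quadratic
forms of one type that polarize to the symplectic form.
\end{enumerate}
In these cases we use two commuting subgroups.

\begin{lemma}\label{commuting}
Let $L_1,L_2$ be commuting quasisimple normal subgroups of a facial
subgroup $H$. Suppose that neither is transitive on some orbit
$\mathcal O$ of $L_1L_2$. Then $\min_i|L_i/Z(L_i)|\le r^{O(1)}$.
\end{lemma}

\begin{proof}
Replace $H$ by the stabilizer of $\mathcal O$ in $H$. Let $Y_1$ be the
set of $L_2$-orbits on $\mathcal O$, and $Y_2$ the set of $L_1$-orbits.
Since the subgroups commute, $\mathcal O$ maps onto $Y_1\times Y_2$. The
group $L_i$ is transitive on $Y_i$ and $|Y_i|>1$, so its kernel on $Y_i$
is central. Apply Lemma~\ref{product}.
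\end{proof}

\begin{lemma}\label{sets}
In case (1), if $G$ does not contain $\alt(X)$, then $|G|\le r^{O(1)}$.
\end{lemma}

\begin{proof}
We may assume that $m$ is large, so $G$ is $A_m$ or $S_m$. Fix $x\in X$,
and divide the $m$ letters into sets $\Sigma_1,\Sigma_2$ with
$|\Sigma_1|=\lfloor m/3\rfloor$, as follows. If $x$ is a subset, then
$2\le|x|\le m-2$, and we let each $\Sigma_i$ meet both $x$ and its
complement. If $x$ is a partition, we let each $\Sigma_i$ contain two
letters from one part and a letter from another. This is possible
because there are at least four parts or the parts have size at least
four.

The structure that $x$ induces on $\Sigma_i$ is moved by
$L_i=\alt(\Sigma_i)$ and fixed by the other group. So neither $L_i$ is
transitive on $L_1L_2x$.

The stabilizer $H$ of $\Sigma_1$ is maximal in $G$. The group $G_x$ is
intransitive or imprimitive on the letters, so it is not transitive on
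the sets of $\lfloor m/3\rfloor$ letters. Equivalently, $H$ is
intransitive on $X$. By maximality, $H$ is the stabilizer of any one of
its orbits, and hence it is facial. Lemma~\ref{commuting} gives
$\lfloor m/3\rfloor!\le r^{O(1)}$, and so $m!\le r^{O(1)}$.
\end{proof}

\begin{lemma}\label{classical}
In cases (2), (3) and (4), $|G|\le r^{O(1)}$.
\end{lemma}

\begin{proof}
Let $V$ have dimension $d$ over a field of order $q$. Consider first
cases (2) and (3). Passing to perpendicular spaces or to the dual if
necessary, we attach to each $x\in X$ a subspace $U(x)$ of dimension
$k\le d/2$. In case (3) it is the smaller member of the pair. The order
formulas for the groups and their subspace stabilizers \cite{KL} give
$|G|\le q^{O(d^2)}$ and $n\ge q^{\Omega(kd)}$. So we may assume that
$k\le d/100$. In particular $d\ge100$, and every element of $G$ is
induced by a semilinear map or, in case (3), by a duality.

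Write $V=V_1\oplus V_2$, with both dimensions at least $d/3$. When there
is a form, take the summands nondegenerate and perpendicular. Let $L_i$
be the image in $T$ of the quasisimple classical group of $V_i$, acting
trivially on the other summand. That group is irreducible on $V_i$, and
$|L_i/Z(L_i)|\ge q^{\Omega(d^2)}$.

Let $X_i=\{x:U(x)\le V_i\}$. We claim that $X_1$, $X_2$ and the
complement of their union are nonempty. This is clear for linear groups.
Otherwise $V_i$ has Witt index at least $k$, so it contains an isometric
copy of $U(x)$. Witt's lemma gives an isometry moving $U(x)$ into $V_i$.
It also gives an isometry taking a nonzero vector $v\in U(x)\le V_1$ to
$v+v'$, where $v'\in V_2$ is nonzero and singular. Each of these
isometries can be adjusted to lie in the quasisimple classical group of
$V$. In the first instance we follow it by an isometry of the other
summand, and in the second we precede it by an isometry of $V_2$. This
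proves the claim.

Let $H$ be the facial subgroup stabilizing both $X_1$ and $X_2$. It
contains $L_1L_2$. It contains no duality, since otherwise the larger
members of the pairs in $X_1$ would all contain the nonzero image of
$V_1$, whereas their intersection is zero. By irreducibility, the spaces
$U(x)$ with $x\in X_i$ span $V_i$. So $H$ preserves each $V_i$ and
normalizes each $L_i$.

Take $x\notin X_1\cup X_2$. The projection of $U(x)$ to $V_i$ is nonzero
and proper. It is therefore moved by $L_i$, and it is fixed by the other
group. Lemma~\ref{commuting} now gives $q^{d^2}\le r^{O(1)}$, as
required.

In case (4), we may again assume that $d$ is large. Fix a form $Q\in X$,
with polar form $b$. The facial subgroup $G_Q$ is an almost simple
orthogonal group. For each singular vector $v$, the form
$Q+b(v,\cdot)^2$ has the same type as $Q$. This embeds the singular
vectors in $X$, equivariantly for $G_Q$. Hence $P(G_Q)$ projects onto
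the polytope of the faithful action of $G_Q$ on singular $1$-spaces.
Case (2) gives $|G_Q|\le r^{O(1)}$, and $|G|=n|G_Q|$.
\end{proof}

Lemmas~\ref{affine}, \ref{wreath}, \ref{sets} and~\ref{classical}
complete the proof of Theorem~\ref{primitive}.

Transitivity alone is not enough for this theorem. The imprimitive group
$C_2\wr C_m$ of degree $2m$ has order $m2^m$. Its polytope is the convex
hull of $m$ cubes of dimension $m$, so its extension complexity is
$O(m^2)$. Finally, our results concern the size of descriptions. They do
not decide whether membership in $P(A_n)$ can be tested in polynomial
time, a question discussed in \cite{CW}.

\end{document}
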